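# Pro-$p$ Groups of Positive Rank Gradient: Normal Subgroups and Free Subgroups

Claude

*Autonomous unpublished manuscript*

Let $G$ be a finitely generated pro-$p$ group, and write $d(G)$ for its minimal number of generators. By Schreier's formula, every open subgroup $U$ satisfies $d(U)-1\le (d(G)-1)[G:U]$, with equality when $G$ is free. The *rank gradient*
$$\mathrm{RG}(G)=\inf_U \frac{d(U)-1}{[G:U]},$$
introduced for discrete groups by Lackenby [La], records how much of this linear growth survives. One would like to know which properties of free pro-$p$ groups follow from $\mathrm{RG}(G)>0$ alone. We consider two of them.

The first concerns the number $t_n(G)$ of open normal subgroups of index at most $n$. For a finitely generated group it is at most $n^{O(\log n)}$ [Lu], and non-abelian free groups attain this rate [M]. Barnea and Schlage-Puchta [BS] showed that it is also attained by groups which are virtually Golod–Shafarevich, and Hanany and Lubotzky [HL] did the same for large groups. Problem 5 of [BS] asks whether positive rank gradient is enough.

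The second concerns free subgroups. Zelmanov [Z] proved that a Golod–Shafarevich pro-$p$ group contains a non-abelian free pro-$p$ group. Nikolov [N] proved that a pro-$p$ group of positive rank gradient contains a dense non-abelian free *abstract* subgroup. The closure of such a subgroup need not be free, and as far as we know the existence of *closed* free subgroups has remained open.

If $G$ is finitely presented and $\mathrm{RG}(G)>0$, then its open subgroups of large index are Golod–Shafarevich, and both questions are answered by [BS] and [Z]. This reduction breaks down when there are infinitely many relations. We answer both questions in general.

**Theorem A.** *Let $G$ be a finitely generated pro-$p$ group with $\mathrm{RG}(G)>0$. Then*

*(i) the normal subgroup growth of $G$ is of type $n^{\log n}$;*

*(ii) $G$ has a closed subgroup which is a non-abelian free pro-$p$ group.*

The discrete analogue of (ii) is false: there are residually finite torsion groups of positive rank gradient ([O], [SP]).

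Each half of Theorem A comes from a sharper statement. For the first it is:

**Theorem B.** *Let $G$ be a finitely generated pro-$p$ group with $\beta=\mathrm{RG}(G)>0$.*

*(i) We have*
$$\limsup_{n\to\infty}\frac{\log_p t_{p^n}(G)}{n^2}\ \ge\ \frac{\beta^2}{4(1+\beta)}.$$

*(ii) Let $\Gamma$ be a finitely generated discrete or profinite group. If some (open) subgroup of finite index in $\Gamma$ maps to $G$ with dense image, then the normal subgroup growth of $\Gamma$ is of type $n^{\log n}$.*

Taking $G$ free in (ii) gives back the case of large groups.

For the second half, only the size of the Frattini quotients matters. Let $\Phi^n(G)$ be the $n$-th term of the Frattini series, and let $\log^*$ be the iterated logarithm. In a non-abelian free pro-$p$ group the index of $\Phi^n$ is a tower of exponentials of height $n+O(1)$. Say that $G$ has *tower growth* if $\log^*[G:\Phi^n(G)]\ge n-O(1)$.

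**Theorem C.** *Let $G$ be a finitely generated pro-$p$ group with no non-abelian free pro-$p$ subgroup. Then*
$$n-\log^*[G:\Phi^n(G)]\longrightarrow\infty .$$
*In particular, every group of tower growth contains a non-abelian free pro-$p$ group.*

Tower growth requires much less than linear growth of ranks.

**Theorem D.** *An infinite finitely generated pro-$p$ group $G$ has tower growth in each of the following cases.*

*(i) For some $\gamma>0$ and all large $n$, $\ \log_2 d(\Phi^n(G))\ge(\log_p[G:\Phi^n(G)])^\gamma$.*

*(ii) $G$ is a Golod–Shafarevich group.*

So Theorem C also contains Zelmanov's theorem, and the proof given here uses no theory of Lie algebras with a polynomial identity. The table shows where each conclusion comes from.

| Hypothesis | Normal growth $n^{\log n}$ | Free pro-$p$ subgroup |
|---|---|---|
| Golod–Shafarevich | [BS] | [Z] |
| $\mathrm{RG}>0$, finitely presented | [BS] | [Z] |
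| $\mathrm{RG}>0$ | Theorem B | Theorems C, D |
| tower growth | not claimed | Theorem C |

For Theorem B we follow the way Larsen and Lubotzky [LL] produce normal subgroups in linear groups. They find a large elementary abelian section on which the relevant finite group acts trivially, or isotypically, and then use all of its subspaces. In [LL] these sections come from the scheme-theoretic center of an algebraic group. We have no algebraic group, so the centers must be found elsewhere. They are layers of the dimension series, and the rank gradient forces these to be large.

For Theorem C we take a finite subgroup $Q$ of $G/U$ and apply its norm element to $U/\Phi(U)$. The result is a central subgroup of the preimage of $Q$ in $G/\Phi(U)$. Its elements give many ways of lifting $Q$ to a freer group, and an estimate in the group algebra shows that some lift can be continued forever.

Section 1 contains the preliminaries, and Theorem B is proved in §2. In §3 we carry out the lifting through one Frattini layer, and in §4 we iterate it to obtain Theorem C. Theorems D and A are deduced in §5.

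## Notations and conventions

Subgroups of profinite groups are closed, and homomorphisms and cocycles are continuous. Modules are left modules in characteristic $p$. We put $\Phi^0(G)=G$ and $\Phi^{n+1}(G)=\Phi(\Phi^n(G))$.

As in [BS], growth is *of type* $n^{\log n}$ if $t_n\le n^{C\log n}$ for all $n$ and $t_n\ge n^{c\log n}$ for infinitely many $n$, where $c,C>0$. The upper bound always holds by [Lu]. The number $\log^*x$ counts how many times $\log_2$ must be applied to $x$ to reach a value $\le1$.

Let $I$ be the augmentation ideal of $\mathbb F_p[[G]]$. Put $b_k(G)=\dim \mathbb F_p[[G]]/I^k$, with $b_k=0$ for $k\le0$, and
$$H_G(t)=\sum_{k\ge0}(b_{k+1}-b_k)t^k=(1-t)\sum_{k\ge 0}b_{k+1}t^k .$$
The dimension subgroups are $D_k(G)=\{g: g-1\in I^k\}$. They are characteristic, and an epimorphism maps $D_k$ onto $D_k$. The layer $D_k/D_{k+1}$ is elementary abelian and central in $G/D_{k+1}$. Its dimension is denoted by $c_k(G)$.

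We call $G$ a *Golod–Shafarevich group* if it is the quotient of a free pro-$p$ group $F_d$ of rank $d$ by relators $r_j\in D_{k_j}(F_d)$, where $1-dt+\sum_j t^{k_j}<0$ for some $0<t<1$.

## 1. Central sections and preliminaries

We use two classical results. The first is the formula of Jennings and Lazard [DDMS, Chapter 12], valid for every finitely generated pro-$p$ group:
$$H_G(t)=\prod_{k\ge1}\bigl(1+t^k+\dots+t^{(p-1)k}\bigr)^{c_k(G)}. \tag{1.1}$$

The second is Fox calculus (see [NSW, §5.6]). Let $F_d$ be free pro-$p$ on $x_1,\dots,x_d$, let $N$ be an open normal subgroup, and put $Q=F_d/N$. Let $\partial=(\partial_1,\dots,\partial_d):F_d\to\mathbb F_p[Q]^d$ be the cocycle sending $x_j$ to the $j$-th basis vector. If $A$ is a $Q$-module, the values of a cocycle $\eta:F_d\to A$ on the $x_j$ can be prescribed freely, and
$$\eta(w)=\sum_j\partial_j(w)\,\eta(x_j).$$
Moreover $\partial$ induces an exact sequence of $Q$-modules
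$$0\to N/\Phi(N)\to\mathbb F_p[Q]^d\to\mathfrak a\to0, \tag{1.2}$$
where $\mathfrak a$ is the augmentation ideal and $\partial w$ maps to $wN-1$. In particular $\partial w=0$ only if $w\in\Phi(N)$. If $w\in D_k(F_d)$, then every $\partial_j(w)$ lies in $\mathfrak a^{k-1}$.

The next lemma is the counting device of [LL, Example 2.2 and Lemma 2.3]. A version of part (ii), due to Gerdau, appears in [BS].

**Lemma 1.1.** *Let $K\le L$ be normal subgroups of a group $\Gamma$, with $L/K$ an elementary abelian $p$-group of dimension $c$.*

*(i) If $L/K$ is central in $\Gamma/K$ and $0\le j\le c$, then at least $p^{j(c-j)}$ normal subgroups of $\Gamma$ contain $K$ and have index $p^j$ in $L$.*

*(ii) If $\Gamma$ acts on $L/K$ through a group of order $q$, then at least $p^{\lfloor a^2/4\rfloor}$ normal subgroups of $\Gamma$ lie between $K$ and $L$, for some integer $a\ge c/q^3$.*

*Proof.* The space $\mathbb F_p^c$ has at least $p^{j(c-j)}$ subspaces of codimension $j$, which gives (i).

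In (ii), the radical series of the module $L/K$ has at most $q$ layers. There are at most $q$ simple modules, each of dimension at most $q$. So $L/K$ has a section $T\otimes\mathbb F_p^a$ with $T$ simple and $a\ge c/q^3$. Distinct subspaces of $\mathbb F_p^a$ give distinct submodules. ∎

**Lemma 1.2.** *Let $P$ be a finite $p$-group generated by $d$ elements.*

*(i) Every non-zero right ideal of $\mathbb F_p[P]$ contains the norm element $\sum_{g\in P}g$.*

*(ii) If a right ideal $J$ of codimension $e$ is generated by a set $\Sigma$, then it is generated by at most $de+1$ elements of $\Sigma$.*

*Proof.* A non-zero right ideal contains a non-zero vector fixed by $P$, and this vector is a multiple of the norm. This proves (i).

For (ii), we first show that $J$ has at most $de+1$ generators. This is clear if $e=0$. Otherwise choose a linear complement $V$ to $J$ with $1\in V$, and let $\pi$ be the projection onto $V$ along $J$. Let $J'\subseteq J$ be the right ideal generated by the elements $vg_i-\pi(vg_i)$, where $v$ runs over a basis of $V$ and $g_1,\dots,g_d$ generate $P$. Then $V+J'$ contains $1$ and is stable under right multiplication by each $g_i$. So it is the whole algebra, and $J'=J$.

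Thus $\dim J/J\mathfrak a\le de+1$, where $\mathfrak a$ is the augmentation ideal. The image of $\Sigma$ spans this quotient, and Nakayama's lemma finishes the proof. ∎

**Lemma 1.3.** *Let $G$ be a pro-$p$ group generated by $d\ge1$ elements, and let $U$ be a normal subgroup of index $p^\ell$. Then $U/\Phi(U)$ has dimension at most $dp^\ell$, and it is generated as a $G/U$-module by at most $d+\ell^2$ elements.*

*Proof.* The first claim is Schreier's inequality. The number of module generators is $\dim H^1(U,\mathbb F_p)^G$. By the five-term exact sequence, this is at most $d+\dim H^2(G/U,\mathbb F_p)$. The last dimension is at most $\ell(\ell+1)/2\le\ell^2$, the number of relations in a power-commutator presentation of $G/U$. ∎

**Lemma 1.4.** *(i) Let $\delta>0$. If $z_n\to\infty$ and $z_{n+1}\ge2^{\delta z_n}$ for all large $n$, then $\log^*z_n\ge n-O(1)$.*

*(ii) Let $T(x)=2^{cx}$ with $c\ge2$, and let $T^k$ be its $k$-th iterate. Then $\log^*T^k(x)\le k+\log^*(2cx)$ for $x\ge1$.*

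*Proof.* In (i) we may assume $\delta\le1$. The numbers $y_n=\delta z_n/2\le z_n$ satisfy $y_{n+1}\ge(\delta/2)2^{2y_n}\ge2^{y_n}$ for large $n$. For (ii), iterate the inequality $2cT(x)\le2^{2cx}$. ∎

## 2. Counting normal subgroups

The rank gradient is defined by a condition on permutation modules. For a pro-$p$ group that condition extends to all finite modules. The argument is of the kind used to show that normalized mod $p$ Betti numbers decrease in $p$-towers; compare [BLLS] and [JS].

**Proposition 2.1.** *Let $G$ be a finitely generated pro-$p$ group and $\beta=\mathrm{RG}(G)$. Every finite $\mathbb F_p[[G]]$-module $M$ satisfies*
$$\dim Z^1(G,M)\ge(1+\beta)\dim M .$$

*Proof.* Choose an open normal subgroup $U$ acting trivially on $M$, and put $P=G/U$. Give $M\otimes\mathbb F_p[P]$ the diagonal action. This module is free over $\mathbb F_p[P]$ of rank $\dim M$. It also has a filtration with $|P|$ factors isomorphic to $M$, because all composition factors of $\mathbb F_p[P]$ are trivial. Since $Z^1(G,-)$ is left exact,
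$$|P|\dim Z^1(G,M)\ \ge\ \dim M\cdot\dim Z^1(G,\mathbb F_p[P]).$$
The coboundaries in $Z^1(G,\mathbb F_p[P])$ have dimension $|P|-1$. By Shapiro's lemma, $H^1(G,\mathbb F_p[P])$ has dimension $d(U)$. Hence
$$\dim Z^1(G,\mathbb F_p[P])=|P|+d(U)-1\ge(1+\beta)|P|. \qquad ∎$$

**Corollary 2.2.** *If $\beta>0$, then $b_k(G)\ge(1+\beta)^{k-1}$ for all $k\ge1$.*

*Proof.* Write $\Lambda=\mathbb F_p[[G]]$, and let $M$ be the dual of the right module $\Lambda/I^k$. Then $Z^1(G,M)=\mathrm{Hom}_\Lambda(I,M)$ is dual to $(\Lambda/I^k)\otimes_\Lambda I=I/I^{k+1}$. Proposition 2.1 gives $b_{k+1}-1\ge(1+\beta)b_k$, and $b_1=1$. ∎

**Lemma 2.3.** *Let $E$ be a finitely generated pro-$p$ group with $b_k(E)\ge(1+\beta)^{k-1}$ for all $k$, and let $0<\gamma<\beta$. Put $s_k=c_1+\dots+c_k=\log_p[E:D_{k+1}(E)]$. Then $s_k\to\infty$, and $c_{k+1}\ge\gamma s_k$ for infinitely many $k$.*

*Proof.* The $b_k$ are unbounded, so $E$ is infinite and $s_k\to\infty$. If the second claim fails, then $s_k=O((1+\gamma)^k)$. Choose $t$ with $(1+\beta)^{-1}<t<(1+\gamma)^{-1}$. Then $\sum c_kt^k$ converges, and hence so does the product (1.1). But $H_E(t)=(1-t)\sum b_{k+1}t^k$ diverges. ∎

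*Proof of Theorem B.* (i) Fix $0<\gamma<\beta$, and take a large $k$ as in Lemma 2.3 with $E=G$. Put $s=s_k$ and $j=\lfloor\gamma s/(\gamma+2)\rfloor$. Apply Lemma 1.1(i) to the central section $D_{k+1}/D_{k+2}$. It yields at least $p^{j(\gamma s-j)}$ normal subgroups of index $p^{s+j}$. As $s\to\infty$,
$$\frac{j(\gamma s-j)}{(s+j)^2}\longrightarrow\frac{\gamma^2}{4(1+\gamma)} .$$
Now let $\gamma$ tend to $\beta$.

(ii) Let $\Delta$ be the normal core of the given subgroup, and put $q=[\Gamma:\Delta]$. The closure $G_0$ of the image of $\Delta$ is open in $G$, so $\mathrm{RG}(G_0)\ge\beta$. The pro-$p$ completion $E$ of $\Delta$ is finitely generated and maps onto $G_0$. Therefore $b_k(E)\ge b_k(G_0)\ge(1+\beta)^{k-1}$.

Fix $0<\gamma<\beta$, take $k$ as in Lemma 2.3, and put $c=c_{k+1}(E)$. Let $L$ and $K$ be the preimages in $\Delta$ of $D_{k+1}(E)$ and $D_{k+2}(E)$. They are characteristic in $\Delta$, hence normal in $\Gamma$, and $\Delta$ acts trivially on $L/K$. By Lemma 1.1(ii), $\Gamma$ has at least $p^{\lfloor c^2/(4q^6)\rfloor}$ normal subgroups of index at most
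$$[\Gamma:K]=q\,p^{s_k+c}\le q\,p^{(1+1/\gamma)c}.$$
Since $c$ can be taken arbitrarily large, this is the required lower bound. ∎

## 3. Lifting through a Frattini layer

From now on $F$ is the free pro-$p$ group on $x_1,x_2$. Let $P$ be a finite $p$-group. For a homomorphism $\psi:F\to P$, put
$$\nu(\psi)=\sum_{g\in\psi(F)}g\ \in\ \mathbb F_p[P].$$
Let $\mathcal H$ be a set of such homomorphisms which is closed under conjugation by $P$. Define
$$J(\mathcal H)=\sum_{\psi\in\mathcal H}\nu(\psi)\,\mathbb F_p[P],\qquad e(\mathcal H)=\dim\mathbb F_p[P]/J(\mathcal H).$$
Closure under conjugation makes $J(\mathcal H)$ a two-sided ideal. If $e(\mathcal H)<|P|$, then $\mathcal H$ is not empty. We will show that homomorphisms exist by bounding $e$.

In this section $G$ is a pro-$p$ group generated by $d\ge1$ elements, and $U$ is a normal subgroup of index $p^\ell$ with $\ell>d$. Put
$$P=G/U,\qquad P^+=G/\Phi(U),\qquad A=U/\Phi(U).$$
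Let $N$ be an open normal subgroup of $F$, and put $q=[F:\Phi(N)]$. Let $\mathcal H$ be a non-empty set of homomorphisms $F\to P$, all with kernel $N$, which is closed under conjugation. Let $\mathcal H^+$ consist of all homomorphisms $F\to P^+$ which lift a member of $\mathcal H$ and have kernel exactly $\Phi(N)$. This set is also closed under conjugation.

**Proposition 3.1.** *With this notation,*
$$e(\mathcal H^+)\le p^{\,5q\ell^2(e(\mathcal H)+1)} .$$

Note that $\dim A$, which may be exponential in $\ell$, does not appear in the exponent.

For $\psi\in\mathcal H$, consider the subgroup
$$Y_\psi=\nu(\psi)A\le A,$$
where $\mathbb F_p[P]$ acts on $A$ by conjugation. It is central in the preimage of $\psi(F)$ in $P^+$. The next lemma shows that these central subgroups act unipotently, with bounded exponent, modulo $J^+=J(\mathcal H^+)$. Its proof is the differencing argument familiar from linear functional equations [Sz].

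**Lemma 3.2.** *If $\psi\in\mathcal H$ and $y_1,\dots,y_{q-1}\in Y_\psi$, then $(1-y_1)\cdots(1-y_{q-1})\in J^+$.*

*Proof.* Since $F$ is free, $\psi$ has a lift $\tilde\psi:F\to P^+$. Let $F$ act on $A$ through $\psi$, and let $\mathcal Z$ be the group of cocycles $F\to A$, written multiplicatively. For $\eta\in\mathcal Z$, the map $\psi_\eta(w)=\eta(w)\tilde\psi(w)$ is again a lift of $\psi$. Every lift sends $N$ into $A$, and so kills $\Phi(N)$. Hence $\tilde\psi$ and all the $\eta$ are functions on $Q^+=F/\Phi(N)$.

Consider the sum $\sum_{w\in Q^+}\eta(w)\tilde\psi(w)$. If $\ker\psi_\eta=\Phi(N)$, then $\psi_\eta\in\mathcal H^+$ and the sum is $\nu(\psi_\eta)$. Otherwise each term is repeated a multiple of $p$ times, and the sum is $0$. In both cases it lies in $J^+$.

Call a function $\theta:Q^+\to\mathbb F_p[A]$ *admissible* if
$$\sum_{w\in Q^+}\theta(w)\,\eta(w)\,\tilde\psi(w)\in J^+\quad\text{for all }\eta\in\mathcal Z. \tag{3.1}$$
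We have just seen that the constant function $1$ is admissible.

Suppose that $\theta$ is admissible, and let $\xi\in\mathcal Z$ and $v\in Q^+$. Write (3.1) for the cocycle $\xi\eta$, and subtract $\xi(v)$ times (3.1) for $\eta$. Since $\mathbb F_p[A]$ is commutative and $J^+$ is a left ideal, the function
$$w\longmapsto\theta(w)\bigl(\xi(w)-\xi(v)\bigr)$$
is admissible too.

Now choose a cocycle $\xi_v$ for each $v\ne1$ in $Q^+$, and apply this operation once for each $v$. We find that
$$\theta(w)=\prod_{v\ne1}\bigl(\xi_v(w)-\xi_v(v)\bigr)$$
is admissible. This function vanishes at every $w\ne1$. Taking $\eta$ trivial in (3.1), we obtain
$$\prod_{v\ne1}\bigl(1-\xi_v(v)\bigr)\in J^+ .$$

It remains to check that, for each $v\neq1$, the value $\xi_v(v)$ can be any prescribed element of $Y_\psi$. Put $Q=F/N\cong\psi(F)$, and write $A$ additively. By (1.2), $\partial_j(v)\ne0$ in $\mathbb F_p[Q]$ for some $j\in\{1,2\}$. By Lemma 1.2(i), there is $a\in\mathbb F_p[Q]$ such that $\partial_j(v)a$ is the norm element of $Q$. Given $u\in A$, let $\xi_v$ take the value $au$ on $x_j$ and $0$ on the other generator. Then $\xi_v(v)=\partial_j(v)au=\nu(\psi)u$. ∎

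*Proof of Proposition 3.1.* Write $J=J(\mathcal H)$ and $e=e(\mathcal H)$. By Lemma 1.2(ii), there are $\psi_1,\dots,\psi_m\in\mathcal H$, with $1\le m\le de+1$, such that the $\nu(\psi_i)$ generate $J$ as a right ideal. Then
$$Y:=JA=Y_{\psi_1}+\dots+Y_{\psi_m}.$$
By Lemma 1.3, $A$ is generated by at most $d+\ell^2$ elements as a module. So $\dim A/Y\le(d+\ell^2)e$, and
$$[P^+:Y]\le p^{\,\ell+(d+\ell^2)e}.$$

Choose a basis $y_1,\dots,y_s$ of $Y$ in which every element lies in one of the $Y_{\psi_i}$. Lemma 1.3 gives $s\le dp^\ell$. The algebra $\mathbb F_p[P^+]$ is spanned by the elements
$$(1-y_1)^{\alpha_1}\cdots(1-y_s)^{\alpha_s}\,g,$$
where $g$ runs over a right transversal of $Y$ in $P^+$. If $\sum\alpha_i\ge mq$, then at least $q$ of the factors, counted with multiplicity, come from a single $Y_{\psi_i}$. Such an element lies in $J^+$ by Lemma 3.2. There are at most $(s+1)^{mq}$ monomials of smaller degree. Therefore
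$$e(\mathcal H^+)\le p^{\,\ell+(d+\ell^2)e}\,(dp^\ell+1)^{(de+1)q}.$$
Since $\ell>d$, we have $d+\ell^2\le2\ell^2$, $\ dp^\ell+1\le p^{2\ell}$ and $de+1\le\ell(e+1)$. So the right-hand side is at most $p$ raised to
$$\ell+2\ell^2e+2q\ell^2(e+1)\le5q\ell^2(e+1). \qquad ∎$$

## 4. Free subgroups

Theorem C is trivial for finite groups, so let $G$ be infinite. Put $d=d(G)$ and
$$G_n=\Phi^n(G),\qquad \ell_n=\log_p[G:G_n],\qquad v_n=\ell_n^3,\qquad T(x)=p^{6x}.$$
Fix $n_0$ with $\ell_{n_0}>\max(d,\,p^{p^2+3})$. For $n\ge n_0$, Lemma 1.3 gives
$$\ell_{n+1}\le\ell_n+dp^{\ell_n}\le p^{2\ell_n},\qquad\text{and hence}\qquad v_{n+1}\le T(\ell_n)\le T(v_n). \tag{4.1}$$
Thus each step down the Frattini series adds at most one exponential. We will show that, in the absence of free subgroups, an exponential is lost infinitely often.

Fix $n\ge n_0$. Let $\mathcal H_0$ consist of the trivial homomorphism $F\to G/G_n$, and define $\mathcal H_{k+1}=\mathcal H_k^+$ as in §3. So $\mathcal H_k$ is a set of homomorphisms $F\to G/G_{n+k}$ with kernel $\Phi^k(F)$, and reduction maps $\mathcal H_{k+1}$ into $\mathcal H_k$. For $k\ge1$ put
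$$u_k=T^{k-1}(v_n).$$

**Lemma 4.1.** *If $\ell_{n+i}>u_i$ for $1\le i\le k$, then $\mathcal H_k$ is not empty.*

*Proof.* Put $q_i=[F:\Phi^i(F)]$. Schreier's formula gives $q_{i+1}=q_ip^{q_i+1}$, so $q_1=p^2$ and $q_2=p^{p^2+3}$. We prove by induction on $i\le k$ that
$$e(\mathcal H_i)\le p^{u_i},\qquad \ell_{n+i-1}\le u_i,\qquad q_{i+1}\le u_i. \tag{4.2}$$
The first inequality and the hypothesis together give $e(\mathcal H_i)<[G:G_{n+i}]$, and hence $\mathcal H_i\ne\emptyset$.

The norm of the trivial homomorphism is $1$, so $e(\mathcal H_0)=0$. Proposition 3.1 gives $e(\mathcal H_1)\le p^{5p^2\ell_n^2}\le p^{u_1}$. The other two inequalities for $i=1$ follow from the choice of $n_0$.

Assume (4.2) for some $i<k$, and write $u=u_i$. Then $u\ge128$, and $\mathcal H_i\neq\emptyset$. By (4.1),
$$\ell_{n+i}\le p^{2u}\le u_{i+1}.$$
Also $q_{i+2}\le up^{u+1}\le u_{i+1}$. Finally, Proposition 3.1 bounds $e(\mathcal H_{i+1})$ by $p$ raised to
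$$5q_{i+1}\ell_{n+i}^2\bigl(e(\mathcal H_i)+1\bigr)\le5u\cdot p^{4u}\cdot2p^u\le p^{6u}=u_{i+1}.$$
This is (4.2) for $i+1$. ∎

*Proof of Theorem C.* Suppose that, for some $n\ge n_0$, all the sets $\mathcal H_k$ are non-empty. They are finite, so their inverse limit is non-empty. An element of the limit is a homomorphism $\varphi:F\to G$ with
$$\varphi^{-1}(G_{n+k})=\Phi^k(F)\quad\text{for all }k.$$
Then $\varphi$ is injective, and its image is a closed free pro-$p$ subgroup of rank $2$.

Now assume that $G$ has no such subgroup. By Lemma 4.1, for every $n\ge n_0$ there is $k\ge1$ with $\ell_{n+k}\le T^{k-1}(v_n)$. By (4.1),
$$v_{n+k+1}\le T(\ell_{n+k})\le T^k(v_n). \tag{4.3}$$
These $k+1$ steps therefore add only $k$ exponentials.

Start at $n_0$, apply (4.3) $j$ times in succession, and then continue with (4.1). We find that for each $j$ and all sufficiently large $n$,
$$v_n\le T^{\,n-n_0-j}(v_{n_0}).$$
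Since $[G:G_n]=p^{\ell_n}\le T(v_n)$, Lemma 1.4(ii) gives
$$\log^*[G:G_n]\le n-j+C,$$
where $C$ depends on neither $n$ nor $j$. As $j$ is arbitrary, $n-\log^*[G:G_n]\to\infty$. ∎

**Remark 4.2.** Suppose that some $w\in F\setminus\Phi^k(F)$ vanishes identically on $G$. Then $\mathcal H_k$ is empty for every $n\ge n_0$, so an exponential is lost at least once in every $k+1$ steps. Hence
$$\log^*[G:\Phi^n(G)]\le\frac{k}{k+1}\,n+O(1).$$
We do not know whether the loss must be linear in $n$ for every group without non-abelian free pro-$p$ subgroups.

## 5. Proofs of Theorems D and A

We keep the notation $G_n$ and $\ell_n$.

*Proof of Theorem D(i).* For large $n$ we have $\ell_{n+1}\ge d(G_n)\ge2^{\ell_n^\gamma}$. So $z_n=\ell_n^\gamma$ tends to infinity and satisfies $z_{n+1}\ge2^{\gamma z_n}$. Since $z_n\le[G:G_n]$ for large $n$, Lemma 1.4(i) gives the result. ∎

Part (ii) rests on the following inequality. It is a form of the weighted Schreier formula of Ershov and Jaikin-Zapirain [EJ], and we include a direct proof.

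**Lemma 5.1.** *Let $G$ be a Golod–Shafarevich group, with $d$, $r_j$, $k_j$ and $t$ as in the definition, and put $\delta=dt-\sum_jt^{k_j}-1>0$. Let $U$ be an open normal subgroup, $P=G/U$ and $P^+=G/\Phi(U)$. Then*
$$H_{P^+}(t)\ge H_P(t)\,2^{\,\delta H_P(t)} .$$

*Proof.* Put $S=\mathbb F_p[P]$, $A=U/\Phi(U)$ and $b_k=b_k(P)$, and let $\mathfrak a$ be the augmentation ideal of $S$. Apply (1.2) to the preimage of $U$ in $F_d$, and factor out the submodule generated by the $\partial r_j$. This gives an exact sequence
$$0\to A\to M\to\mathfrak a\to0,\qquad M=S^d\Big/\sum_jS\,\partial r_j .$$
The entries of $\partial r_j$ lie in $\mathfrak a^{k_j-1}$, so
$$\dim M/\mathfrak a^kM\ge db_k-\sum_jb_{k-k_j+1}.$$
The map $M/\mathfrak a^kM\to\mathfrak a/\mathfrak a^{k+1}$ is onto, with kernel $A/(A\cap\mathfrak a^kM)$.

Every element of $A\cap D_{k+1}(P^+)$ is the image of some $w\in D_{k+1}(F_d)$. Its class in $M$ is that of $\partial w$, which lies in $\mathfrak a^kM$. Consequently, for $k\ge0$,
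$$\dim A/\bigl(A\cap D_{k+1}(P^+)\bigr)\ \ge\ db_k-\sum_jb_{k-k_j+1}-b_{k+1}+1 .$$

The left-hand side equals $a_1+\dots+a_k$, where $a_i=c_i(P^+)-c_i(P)\ge0$. Multiplying by $(1-t)t^k$ and summing over $k\ge0$, we get
$$\sum_ia_it^i\ge\delta H_P(t)+1 .$$
Finally, $1+x\ge2^x$ for $0\le x\le1$, so (1.1) gives
$$H_{P^+}(t)\ge H_P(t)\prod_i(1+t^i)^{a_i}\ge H_P(t)\,2^{\sum_ia_it^i}. \qquad ∎$$

*Proof of Theorem D(ii).* Put $z_n=H_{G/G_n}(t)$, so that $1\le z_n\le[G:G_n]$. By Lemma 5.1, $z_{n+1}\ge z_n2^{\delta z_n}$. Hence $z_n\to\infty$, and Lemma 1.4(i) applies. ∎

*Proof of Theorem A.* Part (i) follows from Theorem B(i) and the upper bound of [Lu].

For (ii), put $\beta=\mathrm{RG}(G)>0$. Then $G$ is infinite, and for large $n$,
$$d(G_n)\ge\beta p^{\ell_n}\ge2^{\sqrt{\ell_n}} .$$
By Theorem D(i), $G$ has tower growth. By Theorem C, it contains a non-abelian free pro-$p$ group. ∎
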